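\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{assum}{Assumptions on $L$}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\tmin}{t_{\min}}
\newcommand{\tmax}{t_{\max}}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\title[Renormalised products]{Renormalised products through a ``carr\'e du champ'' identity: the Anderson operator below dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the product of a function with white noise $\xi$ on a finite measure space carrying only a symmetric sub-Markovian semigroup. If $\|e^{-tL}\|_{1\to\infty}\lesssim t^{-\nu/2}$ with $\nu<4$, we show that $L+\xi$ can be renormalised by a deterministic potential into a self-adjoint operator, which depends continuously on $L$. The statement is false for $\nu=4$. No Leibniz rule, gradient bound or off-diagonal estimate is assumed. They are replaced by a carr\'e du champ identity for the divergent part of the resonant terms.
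\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting}\label{sec:setting}

Let $M$ be a standard Borel space with a finite measure $\mu$. Integrals over $M$ are taken with respect to $\mu$, and an integral operator is identified with its kernel. The norm $\|\cdot\|$ is the operator norm on $L^2(M,\mu)$.

\begin{assum}
The operator $L$ is non-negative and self-adjoint on $L^2(M,\mu)$, and has the following two properties.
\begin{itemize}
\item The semigroup is sub-Markovian: $0\le f\le1$ implies $0\le e^{-tL}f\le 1$.
\item For some $\nu<4$,
\begin{equation}\tag{$U_\nu$}\label{U}
\|e^{-tL}\|_{1\to\infty}\le C_0\,t^{-\nu/2},\qquad 0<t\le1 .
\end{equation}
\end{itemize}
\end{assum}

Condition \eqref{U} becomes weaker as $\nu$ grows. We therefore assume, without loss of generality, that $2<\nu<4$ and that $2/(4-\nu)$ is not an integer. We write $\calF$ for the domain of $L^{1/2}$ and $\calE(f):=\|L^{1/2}f\|_2^2+\|f\|_2^2$.

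Let $\xi$ be white noise on $(M,\mu)$, that is, the centred Gaussian process with $\E\,\xi(f)\xi(g)=\int fg$. It is defined on a probability space $(\Omega,\mathbb P)$. Fix a constant $C_1\ge\max(C_0,2)$.

\begin{definition}
Let $0<\eps\le1$. A symmetric kernel $Q\ge0$ is an $\eps$-regularisation for $L$ if $Q1\le1$, $Q(x,y)\le C_1\eps^{-\nu/2}$,
$$\iint Q(x,y)|f(x)-f(y)|^2\le C_1\eps\,\calE(f),\qquad f\in\calF,$$
and $Q\xi\in L^\infty(M,\mu)$ almost surely.
\end{definition}

The operator $e^{-\eps L}$ is always an example. Indeed $e^{-\eps L/2}$ is Hilbert--Schmidt and maps $L^2$ to $L^\infty$, and the energy bound follows from the spectral theorem. For uniformly elliptic operators on a torus one may also use a smooth, even, non-negative mollifier of width $\sqrt\eps$.

The constants implicit in $\lesssim$ depend only on $\nu$, $C_0$, $C_1$, $\mu(M)$ and the auxiliary exponents at hand.

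\subsection{From the algebra property to singular products}

The Sobolev algebra problem asks when the bounded functions with $L^{\alpha/2}f\in L^p$ are stable under multiplication. It is motivated by partial differential equations on spaces where a semigroup has to stand in for the Fourier transform. Bernicot and Frey \cite{BF} split a product into two paraproducts and a resonant term, and control the latter through a carr\'e du champ identity. On a doubling space with Gaussian upper bounds and an $L^{p_0}$ gradient bound, this gives the algebra property for $\alpha<\min(1,p_0/p)$, improving on \cite{BCF}.

The same splitting underlies the paracontrolled treatment of singular equations \cite{GIP}. There one factor is a distribution, and the resonant term diverges. The model problem is to give a meaning to the Anderson operator $L+\xi$, and hence to the equation $\partial_tu+Lu+\xi u=0$. In dimension $\nu$ the noise has regularity just below $-\nu/2$, and $u$ has regularity at most $2-\nu/2$. So $\xi u$ has no classical meaning when $\nu\ge2$, and the problem becomes critical at $\nu=4$.

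Bailleul, Bernicot and Frey \cite{BB,BBF} brought semigroup paraproducts to this problem, under pointwise bounds on derivatives of the heat kernel. Their method needs a product calculus in H\"older spaces. This corresponds to $p=\infty$, where the above range of $\alpha$ is empty unless $p_0=\infty$. Moreover, the algebra property does fail on some fractals \cite{CR}. One is thus led to ask how much regularity of the space is needed to renormalise the product $\xi u$. We show that none is needed.

\subsection{Main result}

We denote by $\lambda_1\le\lambda_2\le\dots$ the eigenvalues of a semibounded operator with compact resolvent.

\begin{theorem}\label{thm:main}
To every $L$ as in Subsection \ref{sec:setting} one can associate a random self-adjoint operator $H(L)$, and to every regularisation $Q$ for $L$ a deterministic function $c(L,Q)\in L^\infty(M,\mu)$, with the following properties.
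\begin{enumerate}
\item[(a)] Let $L_n$ and $L$ satisfy the assumptions with the same constants, with $L_n\to L$ in the norm resolvent sense. Let $Q_n$ be an $\eps_n$-regularisation for $L_n$, with $\eps_n\to0$ and $Q_n\to I$ strongly. Then
$$H_n:=L_n+Q_n\xi+c(L_n,Q_n)\longrightarrow H(L)$$
in the norm resolvent sense, in probability.
\item[(b)] For every $\beta<2-\nu/2$ one has, uniformly in $n$,
$$\mathbb P\big(\lambda_1(H_n)<-\lambda\big)\lesssim \exp(-\lambda^\beta),\qquad\lambda>0,$$
and the same bound holds for $H(L)$. Almost surely, $H(L)$ has compact resolvent and $\lambda_j(H(L))/\lambda_j(L)\to1$ as $j\to\infty$.
\item[(c)] For $h\in L^\infty(M,\mu)$, replacing $\xi$ by $\xi+h$ replaces $H(L)$ by $H(L)+h$, almost surely.
\end{enumerate}
\end{theorem}

The basic case is $L_n=L$, in which the limit does not depend on the regularisation. By (a) and (b), $e^{-tH_n}\to e^{-tH(L)}$ in norm, in probability, for each $t>0$. This solves the parabolic Anderson model for all initial data in $L^2$. A diagonal argument also gives $H(L_n)\to H(L)$.

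The bound on the dimension cannot be relaxed. On the torus $\mathbb T^4$ the Laplacian satisfies $(U_4)$, and (a) and (b) become incompatible.

\begin{proposition}\label{prop:sharp}
Let $\varphi$ be a smooth, even, compactly supported probability density on $\R^4$, and set $\xi_n=n^4\varphi(n\,\cdot)*\xi$ on $\mathbb T^4$. There are no deterministic functions $c_n\in L^\infty$ such that $H_n=-\Delta+\xi_n+c_n$ converges in probability, in the strong resolvent sense, to a self-adjoint operator, while the negative part of $\lambda_1(H_n)$ stays bounded in probability.
\end{proposition}

Let us describe the idea behind the theorem. The divergent part of the resonant terms is a symmetric kernel $\Sigma(x,y)$, whereas the only counterterm allowed is a potential, for which we take $c=\Sigma1$. The difference $c-\Sigma$ is usually estimated by a Taylor expansion, and this is where smoothness enters. However, $\Sigma$ is \emph{non-negative}. By the carr\'e du champ identity, $c-\Sigma$ is then a Markov generator, and we can absorb it into $L$:
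\begin{equation}\label{eq:idea}
L+Q\xi+c=A+Q\xi+\Sigma,\qquad A:=L+c-\Sigma .
\end{equation}
The operator $A$ is sub-Markovian and has a larger form than $L$, so it inherits \eqref{U}. We choose $\Sigma$ to be computed from the heat kernel of $A$ itself. In the expansion of \eqref{eq:idea} around $A$ the divergences then cancel exactly.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The operator $A$ and the counterterm are constructed in Proposition \ref{prop:fixed}, and their stability is Proposition \ref{prop:stab}. Finitely many resonant terms are estimated in Proposition \ref{prop:res}. The rest of the expansion is handled by Lemma \ref{lem:flow}. These results are put together in Section \ref{sec:main}.
\end{proof}

\subsection{Comparison to previous results and examples}

The Anderson operator was constructed on two- and three-dimensional tori and cubes in \cite{AC,La,GUZ}, on closed surfaces in \cite{Mo}, and on Euclidean domains, for general subcritical potentials, in \cite{MZ}. The parabolic equation is treated on manifolds in \cite{BB,BBF,HS}; see also \cite{Ti} for parabolic Anderson models in geometric settings. The constructions for $\nu\ge2$ that we know of use paracontrolled calculus or regularity structures \cite{Ha}, and rely on a differentiable structure. Theorem \ref{thm:main} covers the whole subcritical range for white noise, with no metric, no locality and no continuity of the heat kernel. Here are some cases to which it applies.

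\begin{itemize}
\item Bounded doubling Dirichlet spaces with Gaussian upper bounds, as in \cite{BCF,BF}, of homogeneous dimension less than $4$. No gradient bound is required.
\item The operators $-\mathrm{div}(a\nabla)$ in dimension $2$ or $3$, with $a$ real, symmetric, uniformly elliptic and only bounded measurable. One may take Dirichlet conditions on any open set of finite measure, or Neumann conditions on a bounded Lipschitz domain. In the latter case a counterterm which varies in space is expected even for the Laplacian \cite{GH}.
\item Any $G$-convergent sequence of such coefficients on a bounded domain, with Dirichlet conditions. Then (a) says that homogenisation and renormalisation commute, whatever the relative speed of the two limits. Periodic results of this kind are in \cite{CFX,HS2}.
\item Fractals of spectral dimension less than $4$, such as the generalised Sierpi\'nski carpets of \cite{BaBa} in $\R^3$ and $\R^4$.
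\item The operator $(-\Delta)^s$ on $\mathbb T^d$ for $d/4<s\le1$. The number of divergent terms tends to infinity as $s\downarrow d/4$.
\end{itemize}

Several of our tools are borrowed. The Riccati equation of Section \ref{sec:main} is the linear case of Polchinski's flow equation \cite{Po}, used for singular equations by Duch \cite{Du}. Power counting with spanning trees is classical \cite{Ri}. So is the expansion around a self-consistent propagator; see \cite{BFS}, and \cite{El} for the lattice Anderson model. To our knowledge, the new points are the use of the Markov property of $A$ in place of regularity, and the argument which makes $A$ unique.

Our result has a restricted scope in some respects. The measure is finite, the equation is linear, and the complex coefficients allowed in \cite{BF} are excluded. We do not enlarge the range of the algebra property; we show that this problem can be solved without it.

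\section{Technical preliminaries}

From now on we replace $L$ by $L+1$, which only shifts all operators by $1$. Thus $L\ge1$, $\calE$ is the form of $L$, and \eqref{U} holds for all $t>0$ with another constant. Set
$$\kappa:=1-\frac\nu4\in\Big(0,\frac12\Big),$$
and let $k_0\ge1$ be the integer with $2k_0\kappa<1<2(k_0+1)\kappa$. We also put
$$\delta:=\min\{2\kappa,\ 1-2k_0\kappa,\ 2(k_0+1)\kappa-1\}>0 .$$

\subsection{Jump perturbations}

By Varopoulos' theorem \cite[Theorem 2.4.2]{Da}, for a symmetric sub-Markovian semigroup the bound $\|e^{-tL}\|_{1\to\infty}\lesssim t^{-\nu/2}$ for all $t>0$ is equivalent to the Sobolev inequality $\|f\|^2_{2\nu/(\nu-2)}\lesssim\calE(f)$. Since $\nu<4$, we have
\begin{equation}\label{eq:sob}
\|f\|_4^2\lesssim\calE(f),\qquad \tr L^{-2}=\int_0^\infty t\,\tr e^{-tL}\,dt\lesssim1 .
\end{equation}

For a kernel $J$ we set
$$\calE_J(f):=\frac12\iint J(x,y)|f(x)-f(y)|^2,\qquad \|J\|_*:=\sup_{\calE(f)\le1}\calE_{|J|}(f).$$
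The kernels with $\|J\|_*<\infty$, modulo those of norm zero, form a Banach lattice $\calB$; completeness follows from monotone convergence.

Suppose that $J\ge0$ is symmetric and that $c=J1$ is bounded. The operator $R=c-J$ satisfies the carr\'e du champ identity
$$R(f^2)=2f\,Rf-2\Gamma_J(f),\qquad\Gamma_J(f)(x):=\frac12\int J(x,y)|f(x)-f(y)|^2\,d\mu(y).$$
Integrating it gives
\begin{equation}\label{eq:carre}
\langle(c-J)f,f\rangle=\calE_J(f).
\end{equation}

We call a self-adjoint operator $A$ \emph{admissible} if $e^{-tA}$ is sub-Markovian and the form of $A$ has domain $\calF$ and lies between $\calE$ and $3\calE$. By Varopoulos' theorem and the spectral theorem, the kernel $p_t$ of $e^{-tA}$ then satisfies
\begin{equation}\label{eq:p}
0\le p_t\lesssim t^{-\nu/2},\qquad p_t1\le1,\qquad\calE_{p_t}\le3t\,\calE .
\end{equation}
If $J\ge0$ and $\|J\|_*\le2$, then $\calE+\calE_J$ is a closed form on which normal contractions operate. Its generator $A_J$ is therefore admissible.

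\subsection{Diagrams}

We call a kernel \emph{stochastic} if it is non-negative and its integrals in either variable are at most $1$. The identity operator is allowed as a stochastic kernel; it simply identifies two variables.

\begin{lemma}\label{lem:tree}
Attach a variable $x_a\in M$ to each vertex of a tree with $m$ edges, and a stochastic kernel $k_e$ to each edge. Then $\int\prod k_e\le\mu(M)$. If $\calE_{k_e}\le\tau\calE$ for every $e$, then for any two vertices $a,b$,
$$\int|f(x_a)-f(x_b)|^2\prod k_e\le2m^2\tau\,\calE(f).$$
\end{lemma}

\begin{proof}
For the first bound, integrate the leaves one after the other. For the second, bound $|f(x_a)-f(x_b)|^2$ by $m$ times the sum of the squared increments along the path from $a$ to $b$. In each term, integrate leaves until only the relevant edge is left.
\end{proof}

In particular, if $Q$ is an $\eps$-regularisation, the covariance $\rho=Q^2$ of $Q\xi$ is stochastic and satisfies
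\begin{equation}\label{eq:rho}
\rho\lesssim\eps^{-\nu/2},\qquad\calE_\rho\lesssim\eps\,\calE .
\end{equation}

A \emph{diagram} consists of the points $1,\dots,2v$, a partition $\pi$ of these points into $v$ \emph{pairs}, and the \emph{edges} $(i,i+1)$. It is a \emph{cycle} if we include the edge $(2v,1)$, and a \emph{chain} otherwise. An interval of points is \emph{closed} if it is a union of pairs. A chain is \emph{primitive} if its only closed interval is the whole chain.

For a set $E$ of edges, let $\ell(E)$ be the number of independent loops in the graph formed by $E$ and all the pairs. Define the degree
$$D(E):=|E|-\frac\nu2\,\ell(E).$$
It is additive over the connected components of this graph.

\begin{lemma}\label{lem:degree}
Assume that $E$ is not the set of all edges of a cycle. Consider a component with $u$ pairs.
\begin{enumerate}
\item[(i)] If it is a closed interval together with all its edges, its degree is $2u\kappa-1$. This is at most $-\delta$ for $u\le k_0$, and at least $\delta$ for $u>k_0$.
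\item[(ii)] Otherwise its degree is at least $\delta$ if it contains an edge, and is $0$ if it does not.
\end{enumerate}
\end{lemma}

\begin{proof}
The edges of the component join its $2u$ points into $a\ge1$ intervals. So there are $2u-a$ edges and $\ell=u-a+1$ loops, and the degree is $a-2+2\kappa\ell$. Case (i) is $a=1$. If $a\ge3$, the degree is at least $1$. If $a=2$, it equals $2\kappa(u-1)$, and $u=1$ exactly when there is no edge.
\end{proof}

Now give each edge a time $t_e>0$. Write $\bt=(t_e)$, with extreme values $\tmin$ and $\tmax$. Let $E_\tau:=\{e:t_e<\tau\}$, and let $E_\infty$ be the set of all edges. We build a spanning tree $\mathcal T$ as follows. Start from all the pairs, examine the edges by increasing time, and keep those which do not close a loop. Set
$$w(\bt):=\prod_{e\notin\mathcal T}t_e^{-\nu/2}.$$
Exactly $\ell(E_\tau)$ edges of $E_\tau$ are discarded. Taking logarithms, we deduce that for every $t>0$,
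\begin{equation}\label{eq:hepp}
w(\bt)\prod_et_e=t^{D(E_\infty)}\exp\left(-\int_0^tD(E_\tau)\frac{d\tau}\tau-\int_t^\infty\big(D(E_\tau)-D(E_\infty)\big)\frac{d\tau}\tau\right).
\end{equation}

\subsection{The two-constants theorem}

\begin{lemma}\label{lem:two}
For every $\eta\in(0,1)$ there is $r_\eta\in(0,1)$ with the following property. Let $\Phi$ be holomorphic on $\{|z|<r\}$ with values in a Banach space. Assume that its norm is at most $B$ on this disc, and at most $b$ on the segment $[0,r)$. Then its norm is at most $b^{1-\eta}(b+B)^\eta$ for $|z|\le r_\eta r$.
\end{lemma}

\begin{proof}
The logarithm of the norm of $\Phi$ is subharmonic. In the disc slit along $[0,r)$, the harmonic measure of the slit seen from $z$ tends to $1$ as $z\to0$. The two-constants theorem \cite[Section 4.3]{Ra} gives the claim.
\end{proof}

\section{The carr\'e du champ correction}

Let $A$ be admissible, with heat kernel $p_t$, let $Q$ be an $\eps$-regularisation, and put $\rho=Q^2$. For a primitive chain $\pi$ with $k\le k_0$ pairs and for $\bt\in(0,1]^{2k-1}$, define
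$$\Sigma_{\pi,\bt}[A](x_1,x_{2k}):=\int\prod_{i=1}^{2k-1}p_{t_i}(x_i,x_{i+1})\prod_{\{i,j\}\in\pi}\rho(x_i,x_j)\,d\mu(x_2)\cdots d\mu(x_{2k-1}).$$
We also allow $Q=I$, with $\eps=0$. In that case we set $\Sigma_{\pi,\bt}=0$ for $k=1$. For $k\ge2$, primitivity prevents the two end points, or two neighbours, from being paired. So the formula still defines a kernel, bounded by $C\prod t_i^{-\nu/2}$ uniformly in $Q$.

\begin{lemma}\label{lem:sigma}
Uniformly in $Q$, and for all admissible $A$,
\begin{equation}\label{eq:size}
\|\Sigma_{\pi,\bt}[A]\|_*\lesssim\tmax\,w(\bt)\le\tmin^{\delta}\prod t_e^{-1}.
\end{equation}
If $J_1,J_2\ge0$ lie in the unit ball of $\calB$, then
\begin{equation}\label{eq:lip}
\|\Sigma_{\pi,\bt}[A_{J_1}]-\Sigma_{\pi,\bt}[A_{J_2}]\|_*\lesssim\|J_1-J_2\|_*\ \tmin^{\delta/2}\prod t_e^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: proof of \eqref{eq:size}.} Suppose that $\eps\le\tmax$. We bound the edges outside $\mathcal T$ by their supremum and apply Lemma \ref{lem:tree} to $\mathcal T$. By \eqref{eq:p} and \eqref{eq:rho}, we may take $\tau\simeq\tmax$.

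If $\eps>\tmax$, we apply Lemma \ref{lem:tree} to the tree formed by all the edges, and bound the pairs by their supremum. This costs $\eps^{-k\nu/2}\le\tmax^{-k\nu/2}$, which is at most $w(\bt)$ because $\ell(E_\infty)=k$. The first inequality follows in both cases.

For $\tau\le\tmax$, the set $E_\tau$ misses an edge. Since $\pi$ is primitive, case (i) of Lemma \ref{lem:degree} does not occur for $E_\tau$. So $D(E_\tau)\ge\delta$ for $\tmin<\tau\le\tmax$. As $D(E_\infty)=2k\kappa-1$, formula \eqref{eq:hepp} with $t=\tmax$ gives
$$\tmax\,w(\bt)\prod t_e\le\tmax^{2k\kappa}(\tmin/\tmax)^\delta\le\tmin^\delta .$$

\emph{Step 2: complex perturbations.} Let $J,J'\ge0$ lie in the unit ball of $\calB$. For complex $|z|\le1/2$, the forms $\calE+\calE_J+z\calE_{J'}$ are uniformly sectorial, with real part at least $\calE/2$. Their generators $A_z$ satisfy $\|L^{1/2}e^{-sA_z}\|\lesssim s^{-1/2}$, and $e^{-sA_z}$ is holomorphic in $z$ \cite[Sections VII.4 and IX.2]{Ka}. Write
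$$e^{-sA_z}=\big(L^{-1/2}\,L^{1/2}e^{-sA_z/2}\big)^2 .$$
By \eqref{eq:sob}, the kernel $p^z_s$ of this operator has norm $\lesssim s^{-1}$ in $L^2(M\times M)$.

Let $s\le1$ and expand $p^z_s$ in a power series. For almost every $x$, the map $z\mapsto p_s^z(x,\cdot)\in L^2$ is holomorphic in $\{|z|<1/4\}$ and bounded there by a number $g(x)$, where $\|g\|_2\lesssim s^{-1}$. For real $z\ge0$ the operator $A_z$ is admissible, so $\|p_s^z(x,\cdot)\|_2\lesssim s^{-\nu/4}\le s^{-1}$. Lemma \ref{lem:two} with $\eta=1/4$ now gives an absolute constant $r>0$ such that
$$\|p^z_s\|_{L^8(M;L^2)}\lesssim s^{-1},\qquad|z|<r .$$
Being bounded in $L^8(M;L^2)$, the map $z\mapsto p_s^z$ is also holomorphic with values in that space.

In the formula for $\Sigma_{\pi,\bt}$, replace each $p_{t_e}(x,y)$ by $\int p^z_{t_e/2}(x,\cdot)\,p^z_{t_e/2}(y,\cdot)$, and call the result $\Phi(z)$. For real $z\ge0$ this is $\Sigma_{\pi,\bt}[A_{J+zJ'}]$. Each edge is now bounded by $h_e(x)h_e(y)$, where $h_e(x):=\|p^z_{t_e/2}(x,\cdot)\|_2$.

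To estimate $\|\Phi(z)\|_*$, use $|f(x_1)-f(x_{2k})|^2\le2|f(x_1)|^2+2|f(x_{2k})|^2$. The integral then factorises over the pairs. Each pair carries at most four functions $h_e\in L^8$, or at most three of them together with $|f|^2\in L^2$. Since $\rho$ is a contraction on all $L^p$ spaces, H\"older's inequality and \eqref{eq:sob} give
$$\|\Phi(z)\|_*\lesssim\prod\|h_e\|_8^2\lesssim\tmin^{-4k},\qquad|z|<r .$$
The same multilinear estimate shows that $\Phi$ is holomorphic with values in $\calB$.

\emph{Step 3: proof of \eqref{eq:lip}.} On $[0,1]$, Step 1 bounds $\|\Sigma_{\pi,\bt}[A_{J+zJ'}]\|_*$ by a multiple of $b:=\tmax w(\bt)$, and $b\ge\tmin$. Apply Lemma \ref{lem:two} with $(4k+1)\eta=\delta/2$. It gives $\|\Phi(z)\|_*\lesssim b\,\tmin^{-\delta/2}$ on a disc centred at $0$ whose radius does not depend on $\bt$. By Cauchy's estimate,
$$\|\Sigma_{\pi,\bt}[A_{J+\theta J'}]-\Sigma_{\pi,\bt}[A_J]\|_*\lesssim\theta\,b\,\tmin^{-\delta/2}$$
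for small $\theta\ge0$. For the other $\theta\le1$ this follows from Step 1.

Now take $J=\min(J_1,J_2)$ and $\theta J'=J_i-J$, with $\theta=\|J_i-J\|_*$. Then $\theta\le\min(1,\|J_1-J_2\|_*)$. Adding the estimates for $i=1,2$ and using \eqref{eq:size} proves \eqref{eq:lip}.
\end{proof}

For $0<T\le1$ define
$$\Sigma_k[A]:=\sum_\pi\int_{(0,T)^{2k-1}}\Sigma_{\pi,\bt}[A]\,d\bt,\qquad\Sigma[A]:=\sum_{k=1}^{k_0}\Sigma_k[A],$$
where $\pi$ runs over the primitive chains with $k$ pairs. These kernels are non-negative. They are symmetric, because reversing a chain preserves primitivity.

The function $\tmin^{\delta/2}\prod t_e^{-1}$ is integrable on $(0,1)^{2k-1}$. By Lemma \ref{lem:sigma} we can thus fix $T$, depending only on $\nu,C_0,C_1,\mu(M)$, so that the following two statements hold. First, $\|\Sigma[A]\|_*\le1$ for all admissible $A$. Second, $J\mapsto\Sigma[A_J]$ is a strict contraction on the non-negative part of the unit ball of $\calB$. Banach's fixed point theorem yields the next result.

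\begin{proposition}\label{prop:fixed}
Let $Q$ be a regularisation for $L$, or $Q=I$. There is a unique admissible operator $A=A(L,Q)$ whose form is $\calE+\calE_{\Sigma[A]}$.
\end{proposition}

Let $Q$ be an $\eps$-regularisation and $\Sigma=\Sigma[A(L,Q)]$. Bounding the pairs by their supremum shows that
$$c(L,Q):=\Sigma1$$
is a bounded function. This is our counterterm. By \eqref{eq:carre} we have $A=L+c(L,Q)-\Sigma$, so that \eqref{eq:idea} holds.

Before passing to the limit, we record a continuity property. Suppose that operators $A_n$ satisfying the first two bounds in \eqref{eq:p} converge to $A$ in the norm resolvent sense. Their semigroups converge in norm. Writing $e^{-tA_n}=(e^{-tA_n/2})^2$, we see that the heat kernels converge in $L^2(M\times M)$, and they are uniformly bounded for fixed $t$.

In a diagram, write each edge as an integral over its midpoint $z_e$. A pair $\{i,j\}$ of interior points then contributes a factor $\langle Q_n\phi_i^n,Q_n\phi_j^n\rangle$. Here $\phi_i^n$ is the product of the two heat kernels joining $x_i$ to the adjacent midpoints. A pair containing an end point $x$ of a chain contributes a heat kernel times $(Q_n^2\phi^n_j)(x)$. If $Q_n\to I$ strongly, all these factors converge boundedly and in measure. We conclude:
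\begin{equation}\label{eq:cont}
\parbox{0.85\textwidth}{For fixed times, the integral of a cycle converges, and for $k\ge2$ the kernel $\Sigma_{\pi,\bt}$ converges boundedly and in $L^2$. The limits depend only on $A$.}
\end{equation}
The same holds for a cycle whose factors involve different indices $n$, all tending to infinity.

\begin{proposition}\label{prop:stab}
In the situation of Theorem \ref{thm:main}(a), $A_n:=A(L_n,Q_n)$ converges to $A(L,I)$ in the norm resolvent sense.
\end{proposition}

\begin{proof}
We have $\frac12L_n^{-1}\le A_n^{-1}\le L_n^{-1}$, and $L_n^{-1}$ converges in norm to the compact operator $L^{-1}$. So the sequence $(A_n^{-1})$ is relatively compact in norm, and each limit point is the inverse of an operator $A$ admissible for $L$. Pass to such a subsequence. It suffices to prove that $A=A(L,I)$.

Fix $\sigma>0$. Let $J_n^\sigma$ be the part of $\Sigma[A_n]$ with $k\ge2$ and $\tmin>\sigma$. By \eqref{eq:size}, the part with $\tmin\le\sigma$ has norm at most $\gamma(\sigma)$, where $\gamma(\sigma)\to0$ as $\sigma\to0$. By \eqref{eq:rho}, the part with $k=1$ and $t_1>\sigma$ has norm $\lesssim\sigma^{-\nu/2}\eps_n$. Both norms are taken relative to $L_n$. With $R_n^\sigma:=J_n^\sigma1-J_n^\sigma$, it follows that
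$$L_n+R_n^\sigma\le A_n\le\big(1+\gamma(\sigma)+o(1)\big)(L_n+R^\sigma_n)$$
in the sense of forms.

By \eqref{eq:cont}, $J_n^\sigma$ converges boundedly and in $L^2$ to the corresponding part $J^\sigma$ of $\Sigma[A]$, computed with $Q=I$. Hence $R_n^\sigma$ converges strongly to $R^\sigma:=J^\sigma1-J^\sigma$. By compactness of $L^{-1/2}$, the operators $L_n^{-1/2}R_n^\sigma L_n^{-1/2}$ converge in norm, and so $(L_n+R_n^\sigma)^{-1}\to(L+R^\sigma)^{-1}$. Passing to the limit in the inequalities between inverses, we get
\begin{equation}\label{eq:sandwich}
L+R^\sigma\le A\le(1+\gamma(\sigma))(L+R^\sigma).
\end{equation}
Let $\sigma\to0$. The form of $A$ is then $\calE+\calE_{\Sigma[A]}$, and Proposition \ref{prop:fixed} identifies $A$.
\end{proof}

\section{The resonant terms}

Let $Q$ be a regularisation and $A=A(L,Q)$. We set
$$K_t:=e^{-tA/2},\qquad G_t:=\int_0^te^{-sA}\,ds .$$
Put $V^{(1)}:=Q\xi$ and $V^{(2k)}:=\Sigma_k[A]$ for $1\le k\le k_0$, and let the other $V^{(j)}$ be zero. Then $V:=\sum_jV^{(j)}$ is bounded and self-adjoint, and $L+Q\xi+c(L,Q)=A+V$.

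Let $N:=2k_0+1$, so that $(N+1)\kappa>1$. For $1\le j\le N$ and $0<t\le T$, the resonant term of order $j$ is the compact self-adjoint operator
\begin{equation}\label{eq:Y}
Y_t^{(j)}:=\sum_{r\ge1}(-1)^{r-1}\sum_{j_1+\dots+j_r=j}K_tV^{(j_1)}G_tV^{(j_2)}\cdots G_tV^{(j_r)}K_t .
\end{equation}

\begin{proposition}\label{prop:res}
Let $0<\kappa'<\kappa$. For all $q\ge2$, with a constant independent of $q$,
$$\big(\E\|Y_t^{(j)}\|^q\big)^{1/q}\lesssim q^{j/2}\,t^{j\kappa'-1}.$$
In the situation of Theorem \ref{thm:main}(a), the operators $Y_t^{(j)}$ built from $(L_n,Q_n)$ converge in $L^2(\Omega)$, for the operator norm. The limit depends only on $L$.
\end{proposition}

\begin{proof}
Fix an integer $m\ge1$. We estimate $\E\tr(Y_1\cdots Y_{2m})$, where each $Y_i$ is the operator $Y_t^{(j)}$ built from some couple $(L,Q)$, possibly depending on $i$.

\emph{Step 1: cancellation.} Insert \eqref{eq:Y} and the definition of $\Sigma_k$, and apply Wick's formula. All integrals converge absolutely, since the regularisations have bounded kernels. We obtain cycles with $2mj$ points, divided into $2m$ blocks of $j$ consecutive points. Consecutive blocks are joined by an edge $K_tK_t'$, to which we give the time $t$. Every edge carries a stochastic kernel bounded by $Ct_e^{-\nu/2}$, and every pair a stochastic kernel $QQ'$. Let $\mathcal A_\pi(\bt)\ge0$ be the integral of the product of these kernels. Lemma \ref{lem:tree}, applied to $\mathcal T$, gives
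\begin{equation}\label{eq:amp}
\mathcal A_\pi(\bt)\lesssim w(\bt).
\end{equation}

Let $\calI(\pi)$ be the family of minimal closed intervals which lie inside a block and have at most $2k_0$ points. Each of them is a primitive chain. They are pairwise disjoint, because a non-empty intersection of two closed intervals of a block is a closed interval.

A term of the expansion is specified by $\pi$ and by the subfamily $\mathcal C\subset\calI(\pi)$ of intervals which come from a factor $\Sigma_k$. Each couple $(\pi,\mathcal C)$ occurs exactly once. The times range over $(0,T)$ for the edges inside an interval of $\mathcal C$, and over $(0,t)$ for the other edges inside the blocks. Replacing $2k$ factors $Q\xi$ by one factor $\Sigma_k$ changes $r$ in \eqref{eq:Y} by $2k-1$. So the sign of the term is $(-1)^{|\mathcal C|}$. Summing over $\mathcal C$, we find
\begin{equation}\label{eq:wick}
\E\tr(Y_1\cdots Y_{2m})=\sum_\pi(-1)^{|\calI(\pi)|}\int_{\Delta_\pi}\mathcal A_\pi(\bt)\,d\bt .
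\end{equation}
Here the variables are the times of the edges inside the blocks, and $\Delta_\pi$ is defined by two conditions:
\begin{itemize}
\item in each $I\in\calI(\pi)$, all times are less than $T$ and at least one is $\ge t$;
\item all the other variables are less than $t$.
\end{itemize}

\emph{Step 2: power counting.} Let $\bt\in\Delta_\pi$. The extreme times $\tmin\le t\le\tmax$ are taken over all edges, including those between blocks.

Suppose that $\tmin<\tau\le t$. Then $E_\tau$ contains no edge between blocks. A closed interval of a block with at most $2k_0$ points contains some $I\in\calI(\pi)$, and hence an edge outside $E_\tau$. So Lemma \ref{lem:degree} gives $D(E_\tau)\ge\delta$.

Suppose now that $t<\tau\le\tmax$. The edges missing from $E_\tau$ all lie in the sets $E^I$ of edges of the intervals $I\in\calI(\pi)$. We restore them one interval at a time. An edge which closes a loop in a graph also closes a loop in any larger graph. Therefore
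$$D(E_\infty)-D(E_\tau)\le\sum_{I\in\calI(\pi)}\big(D(E^I)-D(E^I\cap E_\tau)\big).$$
If $I$ misses an edge, then $D(E^I\cap E_\tau)\ge0$ by primitivity, while $D(E^I)\le-\delta$. At least one $I$ misses an edge, so $D(E_\tau)-D(E_\infty)\ge\delta$.

The whole cycle has $2mj$ edges and $mj+1$ loops, so $D(E_\infty)=2mj\kappa-\nu/2$. By \eqref{eq:hepp},
$$w(\bt)\prod t_e\le t^{2mj\kappa-\nu/2}\,(\tmin/\tmax)^\delta .$$
Moreover $\tmin/\tmax\le\min(t_e/t,t/t_e)$ for every $e$. Hence $(\tmin/\tmax)^\delta$ has a bounded integral against the product of the measures $dt_e/t_e$ of the variable times. There are $2m$ further edges, with time $t$, and so
\begin{equation}\label{eq:dom}
\int_{\Delta_\pi}w(\bt)\,d\bt\lesssim t^{2m(j\kappa-1)-\nu/2}.
\end{equation}

\emph{Step 3: conclusion.} We have $\|Y\|^{2m}\le\tr Y^{2m}$ for self-adjoint $Y$. Choose $m$ with $\nu/(4m)\le\kappa-\kappa'$. Then \eqref{eq:amp}, \eqref{eq:wick} and \eqref{eq:dom} prove the bound for $q=2$. The operator $Y^{(j)}_t$ is a polynomial of degree at most $j$ in $\xi$. For such polynomials, with values in any Banach space, the $L^q$ norm is at most $C_jq^{j/2}$ times the $L^2$ norm \cite[Section 3.2]{dG}. This gives the bound for all $q$.

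Finally, let $Y$ and $Y'$ correspond to two indices $n$ and $n'$, and expand $\E\tr(Y-Y')^{2}$ into four terms of the form \eqref{eq:wick}. By Proposition \ref{prop:stab}, \eqref{eq:cont} and dominated convergence, the four terms have the same limit as $n,n'\to\infty$. Their signs add up to zero, so the sequence is Cauchy. Two sequences with the same $L$ can be interlaced, and so have the same limit.
\end{proof}

\section{Main result}\label{sec:main}

\subsection{Summing the expansion}

We keep the notation of the previous section, and set
$$U_s:=\sum_{j\le N}Y_s^{(j)},\qquad F_s:=\sum_{\substack{i,j\le N\\ i+j>N}}Y_s^{(i)}Y_s^{(j)},\qquad\Lambda(t):=\int_0^t\big(\|U_s\|+t\|F_s\|\big)\,ds .$$
We also write $m_t(\lambda):=\lambda/(e^{t\lambda}-1)$. Then $0\le m_t(A)\le1/t$ and $G_t^{-1}=A+m_t(A)$. The next lemma is deterministic.

\begin{lemma}\label{lem:flow}
Let $0<t\le T$ be such that $\Lambda(t)\le1/20$. Then $A+V+m_t(A)$ is invertible, with inverse
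\begin{equation}\label{eq:S}
S_t=\int_0^tX_sX_s^*\,ds,\qquad\|S_t-G_t\|\le18\,t\Lambda(t).
\end{equation}
Here the operators $X_s$, and auxiliary operators $W_s$, satisfy for $0<s\le t$ the bounds $\|X_s\|\le2$, $\|W_s\|\le2\Lambda(t)/t$ and the equations
\begin{align}
W_s&=-\int_0^sK_{s-r}\big(F_r+U_rW_r+W_rU_r+W_r^2\big)K_{s-r}\,dr,\label{eq:W}\\
X_s&=K_s-\int_0^sX_r(U_r+W_r)K_{s-r}\,dr.\label{eq:X}
\end{align}
In particular $A+V\ge-1/t$.
\end{lemma}

\begin{proof}
Since $V$ is bounded, $B_s:=(1+G_sV)^{-1}$ exists on a maximal interval $[0,t^*)$. On this interval, set $V_s:=VB_s$ and $S_s:=B_sG_s=(G_s^{-1}+V)^{-1}$. We have $\partial_sG_s=K_s^2$ and $B_s^*=1-V_sG_s$, and therefore
$$\partial_sB_s=-B_sK_s^2V_s,\qquad\partial_sV_s=-V_sK_s^2V_s,\qquad\partial_sS_s=B_sK_s^2B_s^* .$$
Put $X_s:=B_sK_s$ and $Y_s:=K_sV_sK_s$. Integrating, we obtain $S_s=\int_0^sX_rX_r^*\,dr$ and
$$X_s=K_s-\int_0^sX_rY_rK_{s-r}\,dr,\qquad Y_s=K_sVK_s-\int_0^sK_{s-r}Y_r^2K_{s-r}\,dr .$$

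The last equation also holds for $\sum_jz^jV^{(j)}$ in place of $V$, when $z$ is small. By \eqref{eq:Y}, the coefficient of $z^j$ in its solution is $Y_s^{(j)}$. Adding the coefficients of order $j\le N$ gives
$$U_s=K_sVK_s-\int_0^sK_{s-r}(U_r^2-F_r)K_{s-r}\,dr .$$
So $W:=Y-U$ satisfies \eqref{eq:W}, and $X$ satisfies \eqref{eq:X}.

Write $\Lambda=\Lambda(t)$ and $\omega(s):=t\sup_{r\le s}\|W_r\|$, for $s\le t$ with $s<t^*$. This function is continuous and tends to $0$ with $s$. By \eqref{eq:W} it satisfies $\omega\le\Lambda+2\Lambda\omega+\omega^2$. Thus $\omega\le1/4$ implies $\omega\le2\Lambda\le1/10$, and by continuity $\omega\le2\Lambda$ throughout. It follows that $\int_0^s\|Y_r\|\,dr\le3\Lambda$. Gronwall's lemma gives $\|X_s\|\le2$, and then $\|X_s-K_s\|\le6\Lambda$.

Consequently $S_s$ stays bounded, and so does $B_s=1-S_sV$. This rules out $t^*\le t$. Finally $\|X_sX_s^*-K_s^2\|\le18\Lambda$, which proves \eqref{eq:S}. The lower bound on $A+V$ follows from $S_t\ge0$ and $m_t(A)\le1/t$.
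\end{proof}

\subsection{End of the proof of Theorem \ref{thm:main}}

Choose $\kappa'<\kappa$ with $(N+1)\kappa'>1$ and $2\kappa'>\beta$. Objects built from $(L_n,Q_n)$ carry the index $n$, and $A:=A(L,I)$.

\emph{Convergence.} By Proposition \ref{prop:res}, $\E\|U^n_s\|\lesssim s^{\kappa'-1}$ and $\E\|F_s^n\|\lesssim s^{(N+1)\kappa'-2}$. Both bounds are integrable in $s$. By dominated convergence, $U^n$ and $F^n$ converge in $L^1(\Omega\times(0,T))$ to limits $U$ and $F$ which depend only on $L$. Let $\Lambda$ be built from these limits. Almost surely, $\Lambda(t)\to0$ as $t\to0$.

Take any subsequence along which $U^n$ and $F^n$ converge almost surely in $L^1(0,T)$. Fix such a sample, and $t$ with $\Lambda(t)<1/20$. Lemma \ref{lem:flow} applies for large $n$. By Proposition \ref{prop:stab}, $K^n_s\to K_s$ in norm for each $s>0$. The function $d(s):=\limsup_{n,n'}\|W_s^n-W_s^{n'}\|$ is bounded, and \eqref{eq:W} together with Fatou's lemma gives
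$$d(s)\le\int_0^s\big(2\|U_r\|+1/t\big)\,d(r)\,dr .$$
So $d=0$, and $W^n_s$ converges for each $s\le t$. The same argument applied to \eqref{eq:X} shows that $X_s^n$ converges. Hence $S_t^n$ converges in norm to a compact operator $S_t\ge0$, which satisfies \eqref{eq:S}.

The operator $S_t$ is injective. Indeed $S_t\ge S_s\ge G_s-18s\Lambda(s)$ for $s\le t$, and $s^{-1}G_s\to I$ strongly as $s\to0$. We may therefore define the self-adjoint operator
\begin{equation}\label{eq:H}
H(L):=S_t^{-1}-m_t(A).
\end{equation}
It has compact resolvent. We have $H_n=(S_t^n)^{-1}-m_t(A_n)$, and $m_t(A_n)\to m_t(A)$ in norm. So $H_n\to H(L)$ in the norm resolvent sense along the subsequence.

It follows that \eqref{eq:H} does not depend on the choice of $t$. By interlacing, it does not depend on the subsequence, nor on the sequence $(L_n,Q_n)$. One such sequence always exists: keep $L$ fixed and regularise with its heat semigroup. Since every subsequence has a further subsequence of the above kind, (a) is proved.

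\emph{The spectrum.} Proposition \ref{prop:res} and Minkowski's inequality give
$$\big(\E\,\Lambda_n(t)^q\big)^{1/q}\lesssim\sum_{j=1}^{2N}\big(q^{1/2}t^{\kappa'}\big)^j ,$$
and the same bound holds for $\Lambda$. Take $q=c\,t^{-2\kappa'}$, with $c$ small. For small $t$, Markov's inequality yields $\mathbb P(\Lambda_n(t)\ge1/20)\le\exp(-c\,t^{-2\kappa'})$, and likewise for $\Lambda$. With $t=1/\lambda$, Lemma \ref{lem:flow} and \eqref{eq:H} give the tail bounds in (b).

Next fix $b>0$, and take $t=b/\lambda_j(A)$ with $j$ large. The $j$-th largest eigenvalue of $G_t$ is $(1-e^{-b})/\lambda_j(A)$. By \eqref{eq:S}, that of $S_t$ differs from it by $o(1/\lambda_j(A))$. Since $0\le m_t(A)\le\lambda_j(A)/b$, the min-max principle and \eqref{eq:H} show that all limit points of $\lambda_j(H(L))/\lambda_j(A)$ lie in
$$\big[(1-e^{-b})^{-1}-b^{-1},\ (1-e^{-b})^{-1}\big].$$
Letting $b\to\infty$, we see that this ratio tends to $1$. Also $\lambda_j(A)/\lambda_j(L)\to1$ by \eqref{eq:sandwich}, because $R^\sigma$ is bounded. This proves (b).

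\emph{Shifts.} By the Cameron--Martin theorem the laws of $\xi$ and $\xi+h$ are equivalent, so (a) also holds for $\xi+h$. The shift replaces $H_n$ by $H_n+Q_nh$. As multiplication operators, the functions $Q_nh$ converge strongly to $h$. Since $H(L)$ has compact resolvent, $H_n+Q_nh\to H(L)+h$ in the norm resolvent sense. This proves (c). \qed

\subsection{Dimension four}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Assume that such functions $c_n$ exist. Cover $\mathbb T^4$ by the cubes $B_i$ of side $2/n$ centred at the grid of mesh $1/n$. Choose smooth functions $\chi_i$ supported in $B_i$, with $\sum\chi_i^2=1$ and $\sum|\nabla\chi_i|^2\le Cn^2$. Let $n^2a_i$ be the lowest Dirichlet eigenvalue of $-\Delta+c_n$ in $B_i$, with normalised eigenfunction $f_i$. Both are deterministic.

The variable $Z_i:=n^{-2}\int\xi_nf_i^2$ is a centred Gaussian. Its variance is bounded below, since the mollification of $f_i^2$ is a probability density supported in a set of measure $O(n^{-4})$. Variables attached to cubes at distance larger than a fixed multiple of $1/n$ are independent. Moreover $\lambda_1(H_n)\le n^2(a_i+Z_i)$.

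It follows that, for every $K$, the number of indices with $a_i\le K$ is bounded in $n$. Otherwise, along a subsequence, one of these indices would satisfy $Z_i<-K-1$ with probability tending to one, and then $\lambda_1(H_n)<-n^2$.

By scaling, the law of $g_i:=n^{-2}\sup_{B_i}|\xi_n|$ depends neither on $i$ nor on $n$, for large $n$. Let $O_n$ be the union of the cubes with $a_i-g_i<2C$. Such a cube has $a_i\le K$ or $g_i>K-2C$. Letting $n\to\infty$ and then $K\to\infty$, we get $\E|O_n|\to0$.

Now use the localisation formula
$$\langle H_nu,u\rangle=\sum_i\langle H_n\chi_iu,\chi_iu\rangle-\int\sum_i|\nabla\chi_i|^2|u|^2 .$$
Denoting the negative part by a subscript minus, it gives
$$n^{-2}\langle H_nu,u\rangle\ge2C\int_{\mathbb T^4\setminus O_n}|u|^2-\big(C+n^{-2}\lambda_1(H_n)_-\big)\|u\|_2^2 .$$
Apply this to $u_n=(H_n-\sqrt{-1})^{-1}1$. Along a subsequence, almost surely, $u_n$ converges in $L^2$ to some $u\ne0$, $|O_n|\to0$ and $n^{-2}\lambda_1(H_n)_-\to0$. The quantities $\langle H_nu_n,u_n\rangle$ are bounded. In the limit we obtain $0\ge C\|u\|_2^2$, a contradiction.
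\end{proof}

\end{document}
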